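\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,booktabs,cite,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title{Vaaler's Inequality for All Intrinsic Volumes\\ of Sections of Cubes and Boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this article, we extend Vaaler's theorem on central sections of the cube from the volume to every intrinsic volume. Let a box with edge lengths $a_1\leq\cdots\leq a_n$ be cut by a $k$-dimensional subspace through its centre. For each $1\leq j\leq k$, the $j$-th intrinsic volume of the section is at least that of the box with edge lengths $a_1,\ldots,a_k$, and only coordinate sections can attain this value. In particular, the coordinate sections of a cube have: i) the least surface area, which settles the minimal perimeter problem in every dimension and codimension; and ii) the least mean width. For every other central section of the unit cube, the $j$-th intrinsic volume divided by $\binom kj$ increases strictly with $j$. We also obtain a dimension-free stability estimate for the first intrinsic volume, and sharp bounds for the dual volumes of projections of the cross-polytope. All these results follow from one inequality for Gaussian vectors conditioned on an orthant.
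\end{abstract}

\section{Introduction}\label{sec:introduction}

Intrinsic volumes are the basic Euclidean measures of the size of a convex body. For a nonempty compact convex set $K$ in a $k$-dimensional Euclidean space with unit ball $B$, they are the coefficients $V_0(K),\ldots,V_k(K)$ in Steiner's formula
\[
\vol_k(K+\rho B)=\sum_{j=0}^k\kappa_{k-j}V_j(K)\rho^{k-j},\qquad\rho\geq0,
\]
where $\kappa_l$ is the volume of the $l$-dimensional unit ball; see \cite{schneider}. Thus $V_k$ is the volume, $2V_{k-1}$ is the surface area, $V_1$ is a multiple of the mean width, and $V_0=1$. Given edge lengths $0<a_1\leq\cdots\leq a_n$, write
\[
R(\mathbf a):=\prod_{i=1}^n\left[-\frac{a_i}2,\frac{a_i}2\right],
\qquad Q_n:=R(1,\ldots,1).
\]
Let $E$ be a linear subspace of $\R^n$ of dimension $k\geq1$. We call $E$ a \emph{coordinate subspace} if it is spanned by $k$ of the standard basis vectors $e_1,\ldots,e_n$. The $j$-th intrinsic volume of a box is the elementary symmetric polynomial $\sigma_j$ of its edge lengths, so we define the section ratios
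\begin{equation}\label{eq:ratio}
D_j:=\frac{V_j(R(\mathbf a)\cap E)}{\sigma_j(a_1,\ldots,a_k)},\qquad j=0,\ldots,k.
\end{equation}
For the unit cube, the denominator is $\binom kj$. The question studied here is whether $D_j\geq1$ always holds, that is, whether the smallest coordinate section minimizes all intrinsic volumes at once.

For the volume, the answer is classical. Motivated by the geometry of numbers, Good conjectured that $\vol_k(Q_n\cap E)\geq1$. Hadwiger \cite{hadwiger} and Hensley \cite{hensley} proved this for hyperplanes, and Vaaler \cite{vaaler} proved it for every $k$. His theorem underlies the form of Siegel's lemma in \cite{bv}. It was extended to $\ell_p$-balls in \cite{mp} and reproved topologically in \cite{ahk}, and a stability estimate for hyperplanes was given in \cite{cnt}. For sections of maximal volume, see Ball \cite{ball86,ball89} and the recent work \cite{vu}. The subject is surveyed in \cite{nt}.

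Much less is known when $j<k$. Answering a question of Pe\l czy\'nski, K\"onig and Koldobsky \cite{kk} found the hyperplane sections of the cube with the largest perimeter, that is, the largest surface area. The minimum, expected at the coordinate hyperplanes, was left undetermined. Karasev \cite{karasev} adapted a dissection argument of Rogers to obtain the sharp lower bound on the surface area for $k=2,3$, and attributed the conjecture for general $k$ to Ivanov. To our knowledge, the general case has remained open, as has the problem for the other intrinsic volumes. Vaaler's theorem does not settle these problems. Combined with the isoperimetric inequality, it bounds the surface area below only by a quantity of order $\sqrt k$, whereas the conjectured value is $2k$.

Another line of work concerns the polar body of a cube section, which is a dilate of a projection of the cross-polytope $B_1^n$. Barthe, Gu\'edon, Mendelson and Naor \cite{bgmn} compared Gaussian averages of the gauges of sections of $\ell_p$-balls. For the cube, this controls the mean width of the polar body, while the mean width of the section itself depends on its support function. Closest to our work in method is the recent proof by Ivanov \cite{ivanov26} of the conjecture, stated in \cite{ivanov21}, that coordinate projections of $B_1^n$ have maximal volume. From that proof we take the decomposition of $E$ into simplicial cones spanned by projected basis vectors, and the observation that these vectors form a contraction. Ivanov needs the Gaussian \emph{measure} of each cone, which can be bounded by comparing densities pointwise. We need the Gaussian \emph{barycentre} of the cone. This is a quotient of two integrals, and the pointwise comparison moves both in the same direction.

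Our main result, Theorem \ref{thm:box}, states that
\[
D_j\geq1\qquad\text{for every box, every subspace $E$, and every }1\leq j\leq k,
\]
and identifies all cases of equality. For the unit cube, Theorem \ref{thm:cube} gives the stronger conclusion that, unless $E$ is a coordinate subspace,
\[
1=D_0<D_1<\cdots<D_{k-1}<D_k=\vol_k(Q_n\cap E).
\]
The comparison of $D_{k-1}$ with $D_0$ solves the minimal perimeter problem. The comparison of $D_k$ with $D_0$ is Vaaler's theorem, which our proof does not use. In addition, Theorem \ref{thm:laplace} extends Ivanov's volume inequality to Gaussian Laplace transforms and to dual volumes. Table \ref{tab:summary} collects these results.

The strategy has a parallel in the study of Value-at-Risk aggregation by Chen, Cheung, Ling, Tang and Yam \cite{cclty}. Their diversification ratio depends on a vector of weights that cannot be controlled. They avoid identifying it, and show that the relevant constant lies on the same side of a benchmark for every value of the weights. This is done by representing the constant through independent variables, and then applying Jensen's inequality and the convex order, the latter one coordinate at a time. In our problem, the uncontrolled weights describe how an intrinsic volume is shared among the faces of a section, and the constant is the mean of a sum of dependent nonnegative variables. We make these variables conditionally independent by the classical Hubbard--Stratonovich transformation, and then compare in the convex order coordinate by coordinate. An additional step is needed because individual coordinates may fall below the benchmark; a nonnegative quadratic form shows that the others compensate. No theorem of \cite{cclty} is used.

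Section \ref{sec:prelim} sets out the geometric framework and some one-dimensional facts. In Section \ref{sec:main}, we prove the Gaussian inequality and apply it to cubes, to boxes, and to the cross-polytope. Section \ref{sec:num} gives explicit examples, and Section \ref{sec:discussion} describes what remains open. The appendices contain the summary table and the proof of a growth formula.

\section{Setting and Preliminaries}\label{sec:prelim}

\subsection{Box Sections and Their Normal Cones}\label{sec:cones}

Intrinsic volumes are increasing under inclusion and do not depend on the ambient space, and $V_j$ is homogeneous of degree $j$. We write $h_K$ for the support function of $K$.

Let $K\subset E$ be a $k$-dimensional polytope, and let $\mathcal F_j(K)$ be the set of its $j$-dimensional faces. The normal cone of a face $F$ is
\[
N_F:=\{y\in E:\langle y,x\rangle=h_K(y)\text{ for all }x\in F\}.
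\]
It is pointed and has dimension $k-\dim F$. Let $\gamma_F$ be the standard Gaussian measure on its linear span. Then $\gamma_F(N_F)$ is the external angle at $F$, and by Section 4.2 of \cite{schneider},
\begin{equation}\label{eq:faces}
V_j(K)=\sum_{F\in\mathcal F_j(K)}\vol_j(F)\,\gamma_F(N_F).
\end{equation}

We also need the first variation of $V_j$, for $1\leq j\leq k$. The following identities for mixed volumes and for the area measure $S_{j-1}(K,\cdot)$ on the unit sphere of $E$ can be found in Sections 4.2, 5.1 and 5.3 of \cite{schneider}. For every nonempty compact convex $L\subset E$,
\begin{gather*}
\kappa_{k-j}V_j(L)=\binom kjV(L[j],B[k-j]),\\
V(L,K[j-1],B[k-j])=\frac1k\int h_L\,dS_{j-1}(K,\cdot),\\
\binom{k-1}{j-1}S_{j-1}(K,\cdot)=\sum_{F\in\mathcal F_{j-1}(K)}\vol_{j-1}(F)\,\mathcal H^{k-j}(N_F\cap\cdot),
\end{gather*}
where $\mathcal H^{k-j}$ is Hausdorff measure. Put $l=k-j+1$ and note that $\int_0^\infty\rho^le^{-\rho^2/2}d\rho=(2\pi)^{(l-1)/2}/\kappa_{l-1}$. Multilinearity of mixed volumes and polar coordinates in $N_F$ then give
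\begin{equation}\label{eq:variation}
\frac{d}{d\tau}\bigg|_{\tau=0+}V_j\bigl((1-\tau)K+\tau L\bigr)
=\sqrt{2\pi}\sum_{F\in\mathcal F_{j-1}(K)}\vol_{j-1}(F)\int_{N_F}(h_L-h_K)\,d\gamma_F.
\end{equation}

Let $P_E$ be the orthogonal projection onto $E$. For $\beta\in\{\pm1,\ldots,\pm n\}$, set $w_\beta:=\operatorname{sgn}(\beta)P_Ee_{|\beta|}$ and $a_\beta:=a_{|\beta|}$. Following the classical method of inner parallel bodies, we move all facets of the box at the same speed. For $s\geq-a_1$, define
\begin{align*}
K_s&:=R(a_1+s,\ldots,a_n+s)\cap E\\
&\phantom{:}=\left\{x\in E:\langle w_\beta,x\rangle\leq\frac{a_\beta+s}2\text{ for all }\beta\right\}.
\end{align*}
For $s>-a_1$, this is a $k$-dimensional polytope. An index $\beta$ is \emph{active} on a face $F$ if its constraint holds with equality on all of $F$. The cone $N_F$ is the positive hull of the vectors $w_\beta$ whose indices are active on $F$.

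Every pointed polyhedral cone can be triangulated without adding generators; see Chapter 3 of \cite{br}. Hence, if $\dim F=k-l$ with $l\geq1$, then $N_F$ is a finite union of cones with disjoint relative interiors, each generated by $l$ linearly independent vectors $w_{\beta_1},\ldots,w_{\beta_l}$ with active indices. We fix one such triangulation for each face and call its members the \emph{cells} of $F$. The Gram matrix of a cell $C$ is
\[
G_C:=\bigl(\langle w_{\beta_i},w_{\beta_{i'}}\rangle\bigr)_{i,i'=1}^l.
\]
Below, $\preceq$ and $\prec$ refer to the usual order on symmetric matrices.

\begin{lemma}[Gram matrices of cells]\label{lemma:gram}
Let $s>-a_1$. Every cell $C$ of every proper face of $K_s$ satisfies $0\prec G_C\preceq I$. If $E$ is not a coordinate subspace, then for each $l\in\{1,\ldots,k\}$, some face of dimension $k-l$ has a cell with $G_C\neq I$.
\end{lemma}

\begin{proof}
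The generators of $C$ are linearly independent. Hence $G_C\succ0$ and the numbers $|\beta_1|,\ldots,|\beta_l|$ are distinct. For $t\in\R^l$, it follows that
\[
t^\top G_Ct=\Bigl|P_E\sum_{i=1}^l\operatorname{sgn}(\beta_i)t_ie_{|\beta_i|}\Bigr|^2\leq|t|^2.
\]

Suppose that $E$ is not a coordinate subspace. The facet normals of the bounded polytope $K_s$ span $E$, so some facet $F'$ has a unit normal that is not of the form $\pm e_i$. Choose a face $F\subseteq F'$ of dimension $k-l$. The ray $N_{F'}$ is an extreme ray of $N_F$, and therefore it contains a generator $w_\beta$ of some cell $C$ of $F$. If $|w_\beta|=1$, then $w_\beta=\pm e_{|\beta|}$, contrary to the choice of $F'$. Thus $G_C$ has a diagonal entry smaller than $1$.
\end{proof}

\subsection{Truncated Normal Laws and Exponential Comparison}\label{sec:onedim}

The following comparison with the exponential law is standard in reliability theory \cite{bp}. We include its short proof.

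\begin{lemma}\label{lemma:exponential}
Let $X$ have mean $\mu$ and a positive, continuous, log-concave density $f$ on $[0,\infty)$. Then $f(0)\mu\leq1$. Moreover, $\Var(X)<\mu^2$ unless $X$ is exponential.
\end{lemma}

\begin{proof}
By Pr\'ekopa's theorem \cite{prekopa} that marginals of log-concave functions are log-concave, the function $\ln S$, where $S(x):=\mathbb P(X>x)$, is concave on $[0,\infty)$. At zero, it has value $0$ and derivative $-f(0)$. Hence $S(x)\leq e^{-f(0)x}$, and integration gives $\mu\leq1/f(0)$. Concavity also gives $S(x+y)\leq S(x)S(y)$, so that
\[
\frac12\E X^2=\int_0^\infty\!\!\int_0^\infty S(x+y)\,dx\,dy\leq\mu^2.
\]
Equality forces $S(x+y)=S(x)S(y)$ for all $x,y\geq0$, in which case $X$ is exponential.
\end{proof}

For $\theta\in\R$, consider the truncated normal density
\[
p_\theta(t):=r(\theta)e^{\theta t-t^2/2},\quad t\geq0,
\qquad\text{where}\quad
\frac1{r(\theta)}:=\int_0^\infty e^{\theta t-t^2/2}dt.
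\]
Let $m(\theta)$ be its mean. Differentiating under the integral sign shows that $r'=-rm$ and that $m'(\theta)$ is the variance of $p_\theta$. Since $\int_0^\infty(t-\theta)e^{\theta t-t^2/2}dt=1$, we have
\begin{equation}\label{eq:m}
m(\theta)=\theta+r(\theta),\qquad m'=1-rm,\qquad m''=r(m^2-m').
\end{equation}
Lemma \ref{lemma:exponential} gives $m'<m^2$. Consequently,
\begin{equation}\label{eq:m-properties}
0<m'<\min\{1,m^2\},\qquad m''>0,\qquad m(0)=\sqrt{2/\pi}.
\end{equation}
The convexity of $m$ is a known property of Mills' ratio \cite{sampford}. For later use, define the absolute constant
\begin{equation}\label{eq:cstar}
c_*:=\frac1{4\pi}\min_{|\theta|\leq1}m''(\theta)>0.
\end{equation}

Finally, $X\leq_{\mathrm{cx}}Y$ means that $\E\phi(X)\leq\E\phi(Y)$ for all convex $\phi$ for which both sides exist. The letter $\xi$ always denotes a standard normal variable.

\section{Extremal Properties of Intrinsic Volumes}\label{sec:main}

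\subsection{Cones with a Contractive Gram Matrix}\label{sec:cone-constant}

We begin with a single cell. In the coordinates given by its generators, the Gaussian measure conditioned on the cell has the following form with $\lambda=0$. Positive values of $\lambda$ are needed only in Section \ref{sec:cross}.

\begin{assumption}[Contractive Gaussian law on an orthant]\label{assume}
The symmetric $l\times l$ matrix $G$ satisfies $0\prec G\preceq I$, the number $\lambda$ is nonnegative, and $T=(T_1,\ldots,T_l)$ has a density proportional to
\[
\exp\Bigl(-\frac12t^\top Gt-\lambda\sum_{i=1}^lt_i\Bigr),\qquad t\in[0,\infty)^l.
\]
\end{assumption}

If $G=I$, the coordinates of $T$ are independent with density $p_{-\lambda}$. We use this case as the benchmark.

\begin{definition}[Cone constant]
Under Assumption \ref{assume}, set
\[
H(G,\lambda):=\frac{\E(T_1+\cdots+T_l)}{l\,m(-\lambda)}.
\]
\end{definition}

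\begin{theorem}[Lower bound for the cone constant]\label{thm:cone}
Under Assumption \ref{assume}, we have $H(G,\lambda)\geq1$, with equality if and only if $G=I$. Moreover,
\begin{equation}\label{eq:cone-quantitative}
H(G,0)\geq1+\frac{c_*}{l}\tr(I-G).
\end{equation}
\end{theorem}

\begin{remark}
The hypothesis $G\preceq I$ cannot be weakened to a bound on the diagonal entries of $G$; see Section \ref{sec:num-cones}.
\end{remark}

To prove Theorem \ref{thm:cone}, we first represent $T$ as a mixture of vectors with independent coordinates. Write
\[
A:=I-G,\qquad\mu:=\E T,\qquad b:=A\mu,\qquad u:=G\mu=\mu-b.
\]

\begin{lemma}\label{lemma:mixture}
Under Assumption \ref{assume}, there is an integrable random vector $\Theta$ with mean $b$ such that, for every $i\in\{1,\ldots,l\}$:
\begin{enumerate}[label=(\roman*)]
\item $\mu_i=\E\,m(\Theta_i-\lambda)$;
\item $b_i+\sqrt{A_{ii}}\,\xi\leq_{\mathrm{cx}}\Theta_i$;
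\item $(u_i+\lambda)\mu_i\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be a standard Gaussian vector in $\R^l$, independent of $T$. Since $A\succeq0$, we may put
\[
Y:=A^{1/2}T+Z,\qquad\Theta:=A^{1/2}Y=AT+A^{1/2}Z.
\]
Clearly $\E\Theta=b$. As $G+A=I$, the joint density of $(T,Y)$ is proportional to
\begin{align}
&\exp\Bigl(-\frac12t^\top Gt-\lambda\sum_{i=1}^lt_i-\frac12|y-A^{1/2}t|^2\Bigr)\nonumber\\
&\qquad=e^{-|y|^2/2}\prod_{i=1}^l\exp\Bigl(\bigl((A^{1/2}y)_i-\lambda\bigr)t_i-\frac{t_i^2}2\Bigr).\label{eq:joint}
\end{align}
Given $Y$, the variables $T_i$ are therefore independent, with densities $p_{\Theta_i-\lambda}$. This proves (i).

The variable $(A^{1/2}Z)_i$ is centred normal with variance $A_{ii}$, and
\[
\E(\Theta_i\mid Z)=b_i+(A^{1/2}Z)_i.
\]
The conditional Jensen inequality now gives (ii).

For (iii), let $f_i$ be the density of $T_i$ obtained by integrating out the other coordinates. It is positive, it is continuous on $[0,\infty)$ by dominated convergence, and it is log-concave by Pr\'ekopa's theorem. Set $t_i=0$ in the normalized form of \eqref{eq:joint} and integrate over all remaining variables. By Tonelli's theorem, \eqref{eq:m} and (i),
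\[
f_i(0)=\E\,r(\Theta_i-\lambda)=\E\,m(\Theta_i-\lambda)-\E(\Theta_i-\lambda)=\mu_i-b_i+\lambda=u_i+\lambda.
\]
Hence (iii) follows from Lemma \ref{lemma:exponential}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Put
\[
m_0:=m(-\lambda),\qquad v:=m'(-\lambda),\qquad c:=\frac v{m_0}.
\]
Since $m$ is increasing and $\lambda\geq0$, \eqref{eq:m-properties} gives $0<c<m_0\leq\sqrt{2/\pi}<1$. Define
\[
\psi(x):=m(x-\lambda)-m_0-vx.
\]
By \eqref{eq:m-properties}, $\psi$ is Lipschitz and strictly convex, with $\psi(0)=\psi'(0)=0$. In particular, $\psi(x)>0$ for $x\neq0$. Lemma \ref{lemma:mixture}(i) shows that
\[
\Delta_i:=\mu_i-m_0-vb_i=\E\psi(\Theta_i)\geq0.
\]

We claim that, for every $i$,
\begin{equation}\label{eq:coordinate}
\mu_i-m_0-c\,b_iu_i\geq(1-c)\Delta_i.
\end{equation}
As $v=cm_0$, the left-hand side equals $\Delta_i-c\,b_i(u_i-m_0)$. We distinguish two cases.
\begin{enumerate}
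\item[i)] Case of $b_i(u_i-m_0)\leq0$: The left-hand side of \eqref{eq:coordinate} is at least $\Delta_i$, and the claim follows.
\item[ii)] Case of $b_i(u_i-m_0)>0$: By Lemma \ref{lemma:mixture}(i) and Jensen's inequality,
\[
u_i=\mu_i-b_i\geq m(b_i-\lambda)-b_i.
\]
The function $x\mapsto m(x-\lambda)-x$ is strictly decreasing and equals $m_0$ at zero. Thus $b_i<0$ would give $u_i>m_0$, which is impossible in the present case. Hence $b_i>0$ and $u_i>m_0>0$. In particular $0<u_i\leq\mu_i$, and Lemma \ref{lemma:mixture}(iii) yields $u_i^2\leq(u_i+\lambda)\mu_i\leq1$. Using $u_i\leq1$, we obtain
\begin{align*}
\mu_i-m_0-c\,b_iu_i&\geq(u_i-m_0)+(1-c)b_i\\
&\geq(1-c)(\mu_i-m_0)\geq(1-c)\Delta_i,
\end{align*}
where the last step uses $vb_i>0$.
\end{enumerate}
This proves \eqref{eq:coordinate}. The matrices $A$ and $G$ commute and are positive semidefinite, so
\[
\sum_{i=1}^lb_iu_i=\mu^\top AG\mu\geq0.
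\]
Summing \eqref{eq:coordinate} over $i$ therefore gives
\begin{equation}\label{eq:sum}
l\,m_0\bigl(H(G,\lambda)-1\bigr)=\sum_{i=1}^l(\mu_i-m_0)\geq(1-c)\sum_{i=1}^l\E\psi(\Theta_i)\geq0.
\end{equation}

To obtain strictness, we replace each $\Theta_i$ in \eqref{eq:sum} by the normal variable of Lemma \ref{lemma:mixture}(ii). Suppose that $b_i\geq0$. Since $\psi$ is nonnegative, convex, and increasing on $[0,\infty)$,
\[
\E\psi(\Theta_i)\geq\E\psi\bigl(b_i+\sqrt{A_{ii}}\,\xi\bigr)
\geq\frac12\E\psi\bigl(\sqrt{A_{ii}}\,|\xi|\bigr)
\geq\frac12\psi\bigl(\sqrt{2A_{ii}/\pi}\bigr).
\]
If $b_i\leq0$, the same argument applies on the event $\{\xi<0\}$. In either case,
\begin{equation}\label{eq:gap}
\E\psi(\Theta_i)\geq\frac12\min\Bigl\{\psi\bigl(\sqrt{2A_{ii}/\pi}\bigr),\ \psi\bigl(-\sqrt{2A_{ii}/\pi}\bigr)\Bigr\}.
\end{equation}
If $G\neq I$, then $A$ is positive semidefinite and nonzero, so $A_{ii}>0$ for some $i$. By \eqref{eq:sum} and \eqref{eq:gap}, $H(G,\lambda)>1$. On the other hand, $H(I,\lambda)=1$ by independence.

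Finally, let $\lambda=0$. By \eqref{eq:cstar}, $\psi(x)\geq2\pi c_*x^2$ for $|x|\leq1$. As $A_{ii}\leq1$, \eqref{eq:gap} gives $\E\psi(\Theta_i)\geq2c_*A_{ii}$. Here $m_0<1$ and $c=(1-2/\pi)\sqrt{\pi/2}<1/2$, so \eqref{eq:cone-quantitative} follows from \eqref{eq:sum}.
\end{proof}

\subsection{Central Sections of Boxes}\label{sec:sections}

Cone constants enter the geometry through the rate at which $V_j(K_s)$ grows with $s$.

\begin{proposition}[Growth formula]\label{prop:growth}
There is a finite set $\mathcal Z\subset(-a_1,\infty)$ with the following property. For $s\in(-a_1,\infty)\setminus\mathcal Z$ and $1\leq j\leq k$, the function $s\mapsto V_j(K_s)$ is differentiable at $s$, and
\begin{equation}\label{eq:growth}
\frac{d}{ds}V_j(K_s)=(k-j+1)\,V_{j-1}(K_s)\sum_C\nu_C\,H(G_C,0).
\end{equation}
The sum runs over the cells $C$ of all faces $F\in\mathcal F_{j-1}(K_s)$, and the weights
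\[
\nu_C:=\frac{\vol_{j-1}(F)\,\gamma_F(C)}{V_{j-1}(K_s)}
\]
are positive and sum to $1$.
\end{proposition}

\begin{proof}
See Appendix \ref{app:growth}.
\end{proof}

Both the cells and their weights depend on $s$ and $E$ in a complicated way. We never need to determine them, because Theorem \ref{thm:cone} places all the constants in \eqref{eq:growth} on the same side of $1$.

\begin{corollary}\label{cor:differential}
For $s\in(-a_1,\infty)\setminus\mathcal Z$ and $1\leq j\leq k$,
\[
\frac{d}{ds}V_j(K_s)\geq(k-j+1)\,V_{j-1}(K_s),
\]
and the inequality is strict if $E$ is not a coordinate subspace.
\end{corollary}

\begin{proof}
By Lemma \ref{lemma:gram} and Theorem \ref{thm:cone}, every constant $H(G_C,0)$ in \eqref{eq:growth} is at least $1$. If $E$ is not a coordinate subspace, at least one of them exceeds $1$.
\end{proof}

\subsubsection{A Common Edge Length}

We first take the box to be the unit cube. To measure how far $E$ is from the coordinate subspaces, set
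\[
\delta(E):=\min_{J\subseteq\{1,\ldots,n\},\,|J|=k}\ \sum_{i\in J}\bigl(1-|P_Ee_i|^2\bigr).
\]
This is half the squared Hilbert--Schmidt distance from $P_E$ to the nearest coordinate projection of rank $k$.

\begin{theorem}[Strict monotonicity in $j$ of the section ratios]\label{thm:cube}
Let $D_j=V_j(Q_n\cap E)/\binom kj$. Then:
\begin{enumerate}[label=(\roman*)]
\item $D_0=D_1=\cdots=D_k=1$ if $E$ is a coordinate subspace;
\item $1=D_0<D_1<\cdots<D_k$ otherwise;
\item $V_1(Q_n\cap E)\geq k+c_*\delta(E)$, and hence $D_j\geq1+c_*\delta(E)/k$ for $1\leq j\leq k$.
\end{enumerate}
\end{theorem}

\begin{remark}
The first bound in (iii) has the optimal order in $\delta(E)$, uniformly in $k$. Let $n=2k$ and $0<\varphi\leq\pi/4$, and let $E$ be spanned by the vectors $e_i\cos\varphi+e_{k+i}\sin\varphi$, $i=1,\ldots,k$. The section is a cube with edge length $1/\cos\varphi$, and
\[
V_1(Q_n\cap E)-k=\frac{k\sin^2\varphi}{\cos\varphi\,(1+\cos\varphi)}\leq k\sin^2\varphi=\delta(E).
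\]
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:cube}]
Part (i) is immediate. For the unit cube, $K_s=(1+s)K_0$. Choose any $s\in(-1,\infty)\setminus\mathcal Z$. By homogeneity,
\[
\frac{d}{ds}V_j(K_s)=j(1+s)^{j-1}V_j(K_0),\qquad V_{j-1}(K_s)=(1+s)^{j-1}V_{j-1}(K_0).
\]
Thus \eqref{eq:growth} becomes
\begin{equation}\label{eq:quotient}
\frac{D_j}{D_{j-1}}=\frac{j\,V_j(K_0)}{(k-j+1)V_{j-1}(K_0)}=\sum_C\nu_C\,H(G_C,0),
\end{equation}
and (ii) follows from Corollary \ref{cor:differential}.

For $j=1$, each cell has $k$ generators, whose indices have distinct absolute values. Hence $\tr(I-G_C)\geq\delta(E)$. Inserting \eqref{eq:cone-quantitative} into \eqref{eq:quotient} gives $D_1\geq1+c_*\delta(E)/k$. Together with (i) and (ii), this proves (iii).
\end{proof}

The case $j=k-1$ solves the minimal perimeter problem.

\begin{corollary}[Minimal perimeter]\label{cor:perimeter}
For $2\leq k\leq n$, every $k$-dimensional central section of $Q_n$ has surface area at least $2k$. Equality holds exactly for the coordinate sections.
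\end{corollary}

\begin{remark}
Monotonicity in $j$ also transfers upper bounds from the volume to the other intrinsic volumes. For instance, Ball's inequality $\vol_k(Q_n\cap E)\leq2^{(n-k)/2}$ from \cite{ball89} gives
\[
\binom kj\leq V_j(Q_n\cap E)\leq2^{(n-k)/2}\binom kj.
\]
\end{remark}

\subsubsection{Heterogeneous Edge Lengths}

For the volume, a box can be reduced to a cube by a linear change of variables. This is not possible for $j<k$, since $V_j$ has no simple transformation rule under linear maps. We instead integrate Corollary \ref{cor:differential}, starting from the value of $s$ at which the shortest edge vanishes.

\begin{theorem}[Minimal intrinsic volumes of box sections]\label{thm:box}
Let $0<a_1\leq\cdots\leq a_n$, let $E\subseteq\R^n$ be a $k$-dimensional linear subspace, and let $1\leq j\leq k$. Then
\begin{equation}\label{eq:box}
V_j\bigl(R(\mathbf a)\cap E\bigr)\geq\sigma_j(a_1,\ldots,a_k).
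\end{equation}
Equality holds if and only if $E$ is a coordinate subspace and the section has edge lengths $a_1,\ldots,a_k$.
\end{theorem}

\begin{proof}
We prove \eqref{eq:box} for all $0\leq a_1\leq\cdots\leq a_n$, $0\leq k\leq n$ and $j\geq0$, by induction on $n+j$. Both sides equal $1$ when $j=0$, and both vanish when $j>k$. We may therefore assume that $1\leq j\leq k$. Put
\[
\phi_j(s):=\sigma_j(a_1+s,\ldots,a_k+s),
\qquad\text{so that}\qquad
\phi_j'=(k-j+1)\phi_{j-1}.
\]

The set $K_{-a_1}$ lies in $e_1^\perp$, which we identify with $\R^{n-1}$. It is the section of the box with edge lengths $a_2-a_1,\ldots,a_n-a_1$ by $E\cap e_1^\perp$, and the latter contains a subspace of dimension $k-1$. Monotonicity of $V_j$ and the induction hypothesis for $(n-1,j)$ give
\begin{equation}\label{eq:start}
V_j(K_{-a_1})\geq\sigma_j(a_2-a_1,\ldots,a_k-a_1)=\phi_j(-a_1).
\end{equation}
If $a_1=0$, this is already \eqref{eq:box}.

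Suppose that $a_1>0$. By Corollary \ref{cor:differential} and the induction hypothesis for $(n,j-1)$,
\begin{equation}\label{eq:slope}
\frac{d}{ds}V_j(K_s)\geq(k-j+1)V_{j-1}(K_s)\geq(k-j+1)\phi_{j-1}(s)=\phi_j'(s)
\end{equation}
for all but finitely many $s\in(-a_1,0)$. The function $s\mapsto V_j(K_s)$ is nondecreasing on $[-a_1,0]$, so its increment is at least the integral of its derivative. Hence
\[
V_j(K_0)-V_j(K_{-a_1})\geq\int_{-a_1}^0\frac{d}{ds}V_j(K_s)\,ds\geq\phi_j(0)-\phi_j(-a_1).
\]
Adding \eqref{eq:start} proves \eqref{eq:box} and completes the induction.

It remains to identify the cases of equality when $a_1>0$. If $E$ is not a coordinate subspace, then the first inequality in \eqref{eq:slope} is strict, and so is \eqref{eq:box}. If $E$ is spanned by $e_{i_1},\ldots,e_{i_k}$ with $i_1<\cdots<i_k$, then the left-hand side of \eqref{eq:box} is $\sigma_j(a_{i_1},\ldots,a_{i_k})$. Now $a_{i_r}\geq a_r$ for each $r$, and $\sigma_j$ is strictly increasing in each variable on $(0,\infty)^k$. Thus equality holds exactly when $a_{i_r}=a_r$ for all $r$.
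\end{proof}

\subsection{Projections of the Cross-Polytope}\label{sec:cross}

We finally turn to the polar body. Let $B_1^n$ be the unit ball of $\ell_1^n$. The norm on $E$ with unit ball $P_EB_1^n$ is
\[
\|y\|_E:=\min\{\|z\|_1:P_Ez=y\}=2h_{Q_n\cap E}(y),
\]
where the second equality is the duality between sections and projections.

\begin{theorem}[Laplace transforms and dual volumes]\label{thm:laplace}
Let $g$ be a standard Gaussian vector in $E$. For every $\lambda>0$,
\begin{equation}\label{eq:laplace}
\E e^{-\lambda\|g\|_E}\leq\bigl(\E e^{-\lambda|\xi|}\bigr)^k.
\end{equation}
Let $U$ and $U'$ be uniformly distributed on the unit spheres of $E$ and $\R^k$, respectively. For every $0<q<k$,
\begin{equation}\label{eq:dual}
\E\|U\|_E^{-q}\leq\E\|U'\|_1^{-q}.
\end{equation}
Both inequalities are strict unless $E$ is a coordinate subspace.
\end{theorem}

\begin{remark}
Up to a common factor, the two sides of \eqref{eq:dual} are the dual volumes of order $q$ of $P_EB_1^n$ and $B_1^k$. Letting $q\uparrow k$ recovers the inequality $\vol_k(P_EB_1^n)\leq2^k/k!$ of \cite{ivanov26}.
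\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:laplace}]
The cells of the vertices of $Q_n\cap E$ cover $E$ and overlap only in null sets. Let $C$ be such a cell. Its generators have indices active at a common vertex, so $\|\sum_it_iw_{\beta_i}\|_E=\sum_it_i$ for $t\in[0,\infty)^k$. Therefore
\[
L_C(\lambda):=\E\bigl(e^{-\lambda\|g\|_E}\mid g\in C\bigr)
=\frac{\int_{[0,\infty)^k}e^{-t^\top G_Ct/2-\lambda\sum_it_i}\,dt}{\int_{[0,\infty)^k}e^{-t^\top G_Ct/2}\,dt}.
\]
By Lemma \ref{lemma:gram} and Theorem \ref{thm:cone},
\[
-\frac{d}{d\lambda}\ln L_C(\lambda)=k\,m(-\lambda)H(G_C,\lambda)\geq k\,m(-\lambda)
=-\frac{d}{d\lambda}\ln\bigl(\E e^{-\lambda|\xi|}\bigr)^k.
\]
Integrating from $0$ and averaging over the cells gives \eqref{eq:laplace}. If $E$ is not a coordinate subspace, then some cell has $G_C\neq I$, and the inequality is strict.

The right-hand side of \eqref{eq:laplace} equals $\E e^{-\lambda\|g'\|_1}$, where $g'$ is standard Gaussian in $\R^k$. Multiplying by $\lambda^{q-1}/\Gamma(q)$ and integrating over $\lambda>0$, we obtain $\E\|g\|_E^{-q}\leq\E\|g'\|_1^{-q}$. In polar coordinates, both sides contain the factor $\E|g|^{-q}$, which is finite for $q<k$. Dividing by this factor proves \eqref{eq:dual}, together with its strict form.
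\end{proof}

\section{Numerical Illustrations}\label{sec:num}

The examples below indicate the size of the quantities in Section \ref{sec:main}. All values come from closed formulas, and none is used in the proofs.

\subsection{Planar cones}\label{sec:num-cones}

Let $G$ be the Gram matrix of two vectors with common length $\rho$ and angle $\varphi\in(0,\pi)$. Integration in polar coordinates gives
\[
H(G,0)=\frac{\pi\tan(\varphi/2)}{2\rho\varphi},
\]
and the condition $G\preceq I$ reads $\rho^2(1+|\cos\varphi|)\leq1$. The values $\rho=1$ and $\varphi=\pi/2$ give the benchmark $H=1$. At a vertex of the regular hexagonal section of $Q_3$, we have $\rho^2=2/3$ and $\varphi=\pi/3$, so that $H=3/(2\sqrt2)\approx1.0607$. Unit vectors at the same angle violate $G\preceq I$, and they give $H=\sqrt3/2<1$.

\subsection{Sections of cubes and boxes}

Table \ref{tab:examples} lists some hyperplane sections. The diagonal sections of $Q_3$ and $Q_4$ are a regular hexagon with edge length $1/\sqrt2$ and a regular octahedron with edge length $\sqrt2$. The section of $Q_{k+1}$ orthogonal to $e_1+e_2$ is a box with one edge of length $\sqrt2$, for which $D_j=1+(\sqrt2-1)j/k$. For $0<\epsilon\leq1$, the section of $R(\epsilon,1,1)$ orthogonal to $(1,1,1)$ is a hexagon with
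\[
D_1=\frac{2+\epsilon}{\sqrt2\,(1+\epsilon)},\qquad D_2=\sqrt3\left(1-\frac\epsilon4\right).
\]

\begin{table}[ht]
\centering
\caption{Section ratios for some hyperplane sections.}\label{tab:examples}
\begin{tabular}{llccc}
\toprule
Box & Normal vector & $D_1$ & $D_2$ & $D_3$\\
\midrule
$Q_3$ & $(1,1,1)$ & 1.061 & 1.299 & --\\
$Q_4$ & $(1,1,1,1)$ & 1.108 & 1.155 & 1.333\\
$Q_4$ & $(1,1,0,0)$ & 1.138 & 1.276 & 1.414\\
$R(0.5,1,1)$ & $(1,1,1)$ & 1.179 & 1.516 & --\\
$R(0.1,1,1)$ & $(1,1,1)$ & 1.350 & 1.689 & --\\
\bottomrule
\end{tabular}
\end{table}

\section{Discussion}\label{sec:discussion}

We have determined the central sections of a box that minimize each intrinsic volume, in all dimensions and codimensions. The proof compares consecutive intrinsic volumes. The growth rate of $V_j$ relative to $V_{j-1}$ is an average of cone constants, and each of these is at least its value for a coordinate section. Starting from $V_0=1$, one reaches the mean width first and Vaaler's volume bound last.

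The case $j=1$ has a statistical interpretation. Let $X$ be an $n\times d$ design matrix of rank $d<n$, let $\varepsilon$ be a standard Gaussian vector in $\R^n$, and let $E$ be the orthogonal complement of the range of $X$. Since $V_1(K)=\sqrt{2\pi}\,\E h_K(g)$, Theorem \ref{thm:cube} gives
\[
\E\min_{z\in\R^d}\|\varepsilon-Xz\|_1=\E\|P_E\varepsilon\|_E\geq(n-d)\sqrt{2/\pi}.
\]
Thus, for every design, a least absolute deviations fit with $d$ parameters lowers the expected sum of absolute errors by at most the contribution of $d$ observations.

Several related questions are not settled here. We have proved the monotonicity of $D_j$ in $j$ only for cubes, and we have not identified the sections that maximize $V_j$. Our argument relies on flat faces, so it does not cover the products of Euclidean balls in \cite{vaaler} or the $\ell_p$-balls in \cite{mp}. Finally, let $M$ be an $n\times k$ matrix of rank $k$, with singular values $s_1,\ldots,s_k$. It is natural to ask whether
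\[
V_j\bigl(\{x\in\R^k:\|Mx\|_\infty\leq1/2\}\bigr)\geq\sigma_j(s_1^{-1},\ldots,s_k^{-1}).
\]
For $j=k$ this is Vaaler's theorem, and for equal singular values it follows from Theorem \ref{thm:cube}. We do not know whether it holds in general.

\appendix

\section{Summary of the Extremal Results}

\begin{table}[!htbp]
\centering
\caption{Bounds for a $k$-dimensional subspace $E\subseteq\R^n$.}\label{tab:summary}
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lll}
\toprule
\textbf{Body} & \textbf{Conclusion} & \textbf{Reference}\\
\midrule
$R(\mathbf a)\cap E$ & $V_j\geq\sigma_j(a_1,\ldots,a_k)$ for all $j$ & Theorem \ref{thm:box}\\
$Q_n\cap E$ & $V_j/\binom kj$ is nondecreasing in $j$ & Theorem \ref{thm:cube}\\
$Q_n\cap E$ & $V_1\geq k+c_*\delta(E)$ & Theorem \ref{thm:cube}\\
$Q_n\cap E$ & Surface area at least $2k$ & Corollary \ref{cor:perimeter}\\
$P_EB_1^n$ & Dual volumes of order $0<q<k$ at most those of $B_1^k$ & Theorem \ref{thm:laplace}\\
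\bottomrule
\end{tabular}
\end{table}

\section{Proof of Proposition \ref{prop:growth}}\label{app:growth}

\begin{proof}
Call a set $\mathcal B$ of $k$ indices a \emph{basis} if the vectors $w_\beta$, $\beta\in\mathcal B$, are linearly independent. For a basis $\mathcal B$, let $x_{\mathcal B}(s)\in E$ be the solution of
\[
\langle w_\beta,x\rangle=\frac{a_\beta+s}2,\qquad\beta\in\mathcal B.
\]
This point is an affine function of $s$. For every index $\beta$, so is the slack
\[
z_{\mathcal B,\beta}(s):=\frac{a_\beta+s}2-\langle w_\beta,x_{\mathcal B}(s)\rangle.
\]
Let $\mathcal Z$ consist of the zeros in $(-a_1,\infty)$ of those slacks that do not vanish identically. This set is finite.

Fix a connected component $\mathcal J$ of $(-a_1,\infty)\setminus\mathcal Z$. On $\mathcal J$, each slack is always positive, always zero, or always negative. The vertices of $K_s$ are the points $x_{\mathcal B}(s)$ all of whose slacks are nonnegative. Hence the bases that give vertices, and the indices that are active at these vertices, are the same for all $s\in\mathcal J$.

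Suppose that $y=\sum_\beta t_\beta w_\beta$, where $t_\beta\geq0$ and all the indices are active at one vertex $x_{\mathcal B}(s)$. Then
\begin{equation}\label{eq:support}
h_{K_s}(y)=\frac12\sum_\beta t_\beta(a_\beta+s),\qquad s\in\mathcal J.
\end{equation}
Indeed, the constraints defining $K_s$ show that the right-hand side is an upper bound, and it is attained at $x_{\mathcal B}(s)$. Every $y\in E$ has such a representation, because the normal cones of the vertices cover $E$. Thus $h_{K_s}$ is affine in $s$ on $\mathcal J$. Equivalently, for $s<s'$ in $\mathcal J$,
\[
K_{(1-\tau)s+\tau s'}=(1-\tau)K_s+\tau K_{s'},\qquad0\leq\tau\leq1.
\]
By multilinearity of mixed volumes, $V_j(K_s)$ is a polynomial in $s$ on $\mathcal J$. Formula \eqref{eq:variation} now gives
\begin{equation}\label{eq:derivative}
\frac{d}{ds}V_j(K_s)=\sqrt{2\pi}\sum_{F\in\mathcal F_{j-1}(K_s)}\vol_{j-1}(F)\int_{N_F}\frac{h_{K_{s'}}-h_{K_s}}{s'-s}\,d\gamma_F.
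\end{equation}

Let $C$ be a cell of $F\in\mathcal F_{j-1}(K_s)$, with generators $w_{\beta_1},\ldots,w_{\beta_l}$, where $l=k-j+1$. Their indices are active at every vertex of $F$. By \eqref{eq:support}, the integrand in \eqref{eq:derivative} therefore equals $\frac12\sum_it_i$ at the point $\sum_it_iw_{\beta_i}\in C$.

The map $t\mapsto\sum_it_iw_{\beta_i}$ is a linear isomorphism from $\R^l$ onto the span of $N_F$, and $|\sum_it_iw_{\beta_i}|^2=t^\top G_Ct$. Under this map, the measure $\gamma_F$ conditioned on $C$ corresponds to the law in Assumption \ref{assume} with $G=G_C$ and $\lambda=0$. Since $m(0)=\sqrt{2/\pi}$,
\[
\sqrt{2\pi}\int_C\frac{h_{K_{s'}}-h_{K_s}}{s'-s}\,d\gamma_F
=\gamma_F(C)\sqrt{\frac\pi2}\;\E\sum_{i=1}^lT_i
=l\,\gamma_F(C)\,H(G_C,0).
\]
Summing over all cells and faces in \eqref{eq:derivative} proves \eqref{eq:growth}. Each weight $\nu_C$ is positive because $C$ has full dimension in the span of $N_F$, and the weights sum to $1$ by \eqref{eq:faces}.
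\end{proof}

\end{document}
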